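\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Hr}{\mathcal{H}_{\mathrm{reg}}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}

\title{Artificial sources and exact controllability for semi-linear wave equations on Lorentzian manifolds}
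\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In inverse problems for non-linear wave equations, interacting waves serve as approximate sources at points that cannot be accessed. We show that such sources can be made exact and of any size. For complex solutions of $\square_gu+qu^m=f$, $m\geq3$, on a spacetime without null conjugate points, every smooth compactly supported source in the null convex hull of an open set can be replaced by a smooth source in the set itself. On closed Riemannian manifolds without conjugate points this gives a sharp non-linear version of the geometric control condition: small smooth data are exactly controllable if and only if every light ray meets the hull of the control region. A variant of the method applies to real solutions when $m$ is odd. In particular, the defocusing cubic equation on a closed non-positively curved manifold of dimension two or three can be steered between any two smooth states, from any open set, in a time independent of the states. In the real case the controlled solution is continuous.
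\end{abstract}

\section{Introduction}

Let $(N,g)$ be a globally hyperbolic Lorentzian manifold of dimension $n+1$, $n\geq2$. We write $N=\R\times M$ and $g=-\alpha\,dt^2+h$, where $\alpha>0$ is a smooth function and $h$ is a family of Riemannian metrics on $M$ depending smoothly on $t$. This paper asks what a source confined to an open set $\cO\subset N$ can do to the solutions of
\begin{equation}\label{eq:main}
P(u):=\square_gu+F(x,u)=f,\qquad F(x,u)=\sum_{p=0}^mq_p(x)u^p .
\end{equation}
Here $x\in N$, $\square_g=-\operatorname{div}_g\nabla$ and $m\geq3$. The coefficients $q_p$ are smooth and $q_m$ has no zeros. Functions are complex valued unless we say otherwise.

The question comes from inverse problems. The boundary control method \cite{Be} relies on the approximate controllability of linear waves, which follows from Tataru's unique continuation theorem \cite{Ta}. Unique continuation can fail if the coefficients are only smooth in time \cite{AB}, and the results \cite{AFO,FO,ORS} on linear equations in this class use additional hypotheses. Kurylev, Lassas and Uhlmann \cite{KLU} found a substitute for controllability in the non-linear case: waves sent from $\cO$ interact and imitate a point source outside $\cO$. Boundary measurements were treated in \cite{HUZ}. Our starting point is the work of Lassas, Liimatainen, Potenciano-Machado and Tyni \cite{LLPT}, who made the idea quantitative. They formed approximate delta functions from products of complex Gaussian beams and deduced H\"older stability for the coefficient of $\square_gu+qu^m=0$. See also \cite{LLPoT}. In these works the artificial source is one term in a small amplitude, high frequency expansion. We ask whether a prescribed source can be produced exactly, and where.

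This is also a question in control theory. Exact controllability of the linear wave equation is governed by the geometric control condition, which requires every light ray to meet the control region \cite{Ra,RT,BLR,BG,LLTT}. Under this condition, subcritical defocusing equations are controllable in a time that depends on the size of the data \cite{DLZ,JL13}, and in a uniform time if the low frequencies of the data are small \cite{DL}. For the problem of a uniform time for all data, see \cite{DLZ,ZZ}. Without geometric control there are results on the decay of damped waves \cite{JL20}, but we know of no published exact controllability theorem for \eqref{eq:main}. Global controllability in small time has recently been obtained for non-linear Schr\"odinger equations on the torus \cite{NLS}, where the linear equation is controllable as well. The principle that a non-linearity can improve controllability underlies Coron's return method \cite{Co} and the work of Agrachev and Sarychev \cite{AS}.

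\subsection{Main results}

A \emph{light segment} is a curve $\exp_x(s\xi)$, $0\le s\le1$, where $\xi$ is future-directed and lightlike. It is \emph{regular} if none of its points is conjugate to $x$ along it. A \emph{light ray} is an inextendible lightlike geodesic. For $S\subset N$ put $S^{(0)}=S$, and let $S^{(j+1)}$ be the union of $S^{(j)}$ and of all light segments with both ends in $S^{(j)}$. The \emph{null convex hull} of $S$ is
\[
\cH(S)=\bigcup_{j\geq0}S^{(j)} .
\]
For an open set $\cO$, we define $\cO=\cO_0\subset\cO_1\subset\cdots$ and $\Hr(\cO)=\bigcup_j\cO_j$ in the same way, using only regular segments. All these sets are open. If $g$ has no null conjugate points, then $\Hr(\cO)=\cH(\cO)$.

\begin{theorem}[Exact artificial sources]\label{thm:source}
Let $\cO\subset N$ be open. For every $u\in C^\infty(\Hr(\cO))$ and $f\in C_c^\infty(\Hr(\cO))$ there is $w\in C_c^\infty(\Hr(\cO))$ such that
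\[
P(u+w)-P(u)-f\in C_c^\infty(\cO).
\]
\end{theorem}

There is no smallness assumption, and no condition on the sign of $q_m$ or on the size of $m$ relative to $n$. The metric and the coefficients may depend on time in any smooth way.

In the remaining results $M$ is closed and connected, $X=[0,T]\times M$ and $\cO\subset(0,T)\times M$. A \emph{state} is an element of $C^\infty(M)^2$, and $u[t]=(u,\p_tu)(t,\cdot)$. An \emph{$\cO$-trajectory} is a function $u\in L^\infty(X)$, smooth near $t=0$ and $t=T$, such that the distribution $P(u)$ has compact support in $\cO$. We say that it \emph{joins} $u[0]$ to $u[T]$. It is the only bounded solution with its initial state and its source, see Section~\ref{sec:forward}. Taking $f=-P(u)$ in Theorem~\ref{thm:source} gives:

\begin{corollary}[Control from the hull]\label{cor:hull}
Two states are joined by a smooth $\cO$-trajectory if and only if they are joined by a smooth $\Hr(\cO)$-trajectory.
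\end{corollary}

The next theorem shows that the hull is the correct set.

\begin{theorem}[Non-linear geometric control condition]\label{thm:sharp}\leavevmode
\begin{enumerate}
\item[(a)] Suppose that some light ray misses $\cH(\cO)$. Then the initial states that are joined to a given final state by an $\cO$-trajectory form a meagre subset of $C^\infty(M)^2$.
\item[(b)] Let $g=-dt^2+h$, where $h$ is a Riemannian metric on $M$ without conjugate points, and let $F=q_mu^m$. There is a neighbourhood of zero in $C^\infty(M)^2$ in which any two states are joined by a smooth $\cO$-trajectory if and only if every light ray meets $\cH(\cO)$.
\end{enumerate}
\end{theorem}

For real solutions we have the following counterpart of Corollary~\ref{cor:hull}.

\begin{theorem}[Real solutions]\label{thm:real}
Let $m$ be odd and let the coefficients $q_p$ be real. Assume that $\{t_0\}\times M\subset\cO_1$ for some $t_0$. If two states are joined by a smooth real $\cO_1$-trajectory, then they are joined by a continuous real $\cO$-trajectory.
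\end{theorem}

\begin{corollary}[Large data in a uniform time]\label{cor:global}
Let $g=-dt^2+h$ with $h$ independent of $t$, and let $U\subset M$ be open and non-empty. There is $T_0$, depending only on $(M,h)$ and $U$, such that the following holds for $T\geq T_0$ and $\cO=(0,T)\times U$. Let $u_-$ and $u_+$ be smooth solutions of $P(u)=0$ on $[0,T/2]\times M$ and $[T/2,T]\times M$, respectively.
\begin{enumerate}
\item[(a)] If $h$ has no conjugate points, a smooth $\cO$-trajectory joins $u_-[0]$ to $u_+[T]$.
\item[(b)] If $h$ has non-positive sectional curvature, $m$ is odd, and $q_p$ and $u_\pm$ are real, a continuous real $\cO$-trajectory joins $u_-[0]$ to $u_+[T]$.
\end{enumerate}
\end{corollary}

Smooth real solutions of $\square_gu+u^3=0$ are global when $n\le3$, so in that case (b) applies to all pairs of real states. The manifold may be hyperbolic and $U$ may be an arbitrarily small ball. The linear equation is then not exactly controllable in any time.

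The boundary value problem of \cite{LLPT} on a domain $\Omega\subset M$ corresponds to $\cO=(0,T)\times(M\setminus\overline\Omega)$, with the boundary values of the trajectory as Dirichlet data. For example, let $\overline\Omega=[-1,1]\times S^1$ have the metric $ds^2+a(s)^2d\vartheta^2$. The meridians have no conjugate points, so $\{T/2\}\times M\subset\cO_1$ for $T>4$. Thus Theorems~\ref{thm:source} and~\ref{thm:real} also apply in the presence of stably trapped rays.

Theorem~\ref{thm:source} also limits what passive observations can determine. Suppose that a second operator $\tilde P$, possibly with a different metric, agrees with $P$ outside a compact subset of $\Hr(\cO)$. Then every smooth solution of $\tilde P(u)=0$ agrees outside $\Hr(\cO)$ with a solution of \eqref{eq:main} whose source lies in $\cO$.

\begin{remark}
Theorem~\ref{thm:source} is false for real solutions if $m$ is even. In Minkowski space, let $\cO$ consist of two small balls around the ends of a light segment along which $t=x_1$. Let $F=u^m$, $u=0$, and let $f\le0$ be non-zero and supported near the midpoint. Pairing with a plane wave $z(t+x_1)\geq0$ that vanishes on $\cO$ and is positive on $\supp f$ gives $\int w^mz<0$.

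We leave open the case $m=2$, the use of segments with conjugate points, and whether Theorem~\ref{thm:real} holds with smooth trajectories or with the full hull. We do not estimate the cost of the controls.
\end{remark}

\subsection{Sketch of the proof of Theorem \ref{thm:source}}

We send $m$ waves of frequency $\lambda^2$ along a regular segment whose ends lie in $\cO$. They are emitted at one end and absorbed at the other. Their directions differ by angles of order $\lambda^{-1}$, and can be chosen so that the sum of the $m$ phases is a coordinate $\tau$ along the segment.

Any $m-1$ of the phases then behave like independent random angles, but all $m$ of them do not. If the waves have periodic profiles $\varphi_1,\dots,\varphi_m$, the average of their product is the convolution
\[
(\varphi_1*\cdots*\varphi_m)(\tau).
\]
We fix the first $m-1$ profiles and choose the last one so that this is a prescribed function of $\tau$. Doing so on each nearby ray produces any source in a tube around the segment. The oscillating terms created by the non-linearity travel along the tube, and they are removed by solving transport equations.

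The result is an error of size $O(\lambda^{-J})$ for any $J$. We regard this error as a new source and repeat the construction at a higher frequency. The new amplitude is the $m$th root of the error, while the new frequency is a power of $\lambda$ that does not depend on $J$. Therefore the iteration converges in $C^\infty$.

Complex waves can be chosen so that their moments of order less than $m$ vanish. Real waves have a positive second moment, which changes the equation. For Theorem~\ref{thm:real} we fix the moments of all waves in advance and include them in the equation from the start.

The scaling and the creation of a mean field come from diffractive non-linear geometric optics \cite{Hu,JMR}. Cancelling an error by faster oscillations is the idea of convex integration \cite{Na,DS}. Infinite superpositions of oscillating waves also appear in the non-uniqueness constructions \cite{AB,Me}.

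\subsection{Lorentzian geometry tools}

A \emph{tube} is a set $\cT=\{0\le\tau\le1,\ |y|\le2r_0\}$ inside a coordinate chart $(\tau,y)\in\R\times\R^n$ in which
\begin{equation}\label{eq:tube}
c:=g(\nabla y_2,\nabla y_2)>0,\qquad \nabla y_1=\tfrac c2\,\p_\tau .
\end{equation}
It follows that $g(\nabla y_1,\nabla y_1)=g(\nabla y_1,\nabla y_2)=0$. The \emph{ends} of $\cT$ are its subsets $\{\tau=0\}$ and $\{\tau=1\}$, and its \emph{core} is $\{0<\tau<1,\ |y|<r_0\}$. The following lemmas are proved in Appendix~\ref{app:geo}.

\begin{lemma}[Tubes]\label{lem:tube}
Every point of $\cO_1$ lies in the core of a tube $\cT\subset\cO_1$ whose ends are contained in $\cO$.
\end{lemma}

\begin{lemma}[Returning geodesics]\label{lem:return}
Let $g$, $U$ and $\cO$ be as in Corollary~\ref{cor:global}, and let $T$ be large. Then $\{T/2\}\times M$ is contained in $\cO_2$ if $h$ has no conjugate points, and in $\cO_1$ if $h$ has non-positive curvature.
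\end{lemma}

\subsection{Preliminary definitions}

We write $\cD^s=H^s(M)\times H^{s-1}(M)$ and $E^s=\bigcap_{0\le k\le s}C^k([0,T];H^{s-k}(M))$. The space $E^s$ is an algebra for $s>(n+1)/2$. A \emph{profile} on a tube is a finite sum
\[
V(x,\theta)=\sum_{\kappa\in\Z^d}V_\kappa(x)\e^{\ii\kappa\cdot\theta},\qquad V_\kappa\in C^\infty(\cT),\quad d=2m-2 .
\]
Its mean over $\theta$ is $\av V$, and its oscillating part is $V^{\rm osc}=V-\av V$.

\subsection*{Structure of the paper}

Section~\ref{sec:forward} contains two facts about the forward problem, and Section~\ref{sec:waves} constructs the oscillating waves. Theorems~\ref{thm:source}, \ref{thm:sharp} and~\ref{thm:real} are proved in Sections~\ref{sec:source}, \ref{sec:sharp} and~\ref{sec:real}. The appendices contain the geometric lemmas and a standard local control argument.

\section{Well-posedness of the forward problem}\label{sec:forward}

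In this section $M$ is closed. We use the energy estimate
\begin{equation}\label{eq:energy}
\norm z_{E^{s+1}}\le C_s\big(\norm{\square_gz}_{E^s}+\norm{z[0]}_{\cD^{s+1}}\big).
\end{equation}
Bounded solutions of \eqref{eq:main} are unique. Indeed, the difference $z$ of two of them has zero initial data and solves $\square_gz=-Qz\in L^\infty$ with $Q$ bounded. Hence $z\in E^1$, and $z=0$ by Gr\"onwall's inequality.

We also need to perturb solutions that are bounded but oscillate rapidly.

\begin{lemma}\label{lem:stab}
Let $\Lambda\geq1$ and $H(x,z)=\sum_{p=1}^mh_p(x)z^p$, where $\norm{h_p}_{C^j(X)}\le A_j\Lambda^j$ for all $j$. For each integer $s>(n+1)/2$ there is $C$, depending on $s$ and $(A_j)$ but not on $\Lambda$, with the following property. If $r\in C^\infty(X)$ and $C\Lambda^{3s}\norm r_{E^s}\le1$, then
\[
\square_gz+H(x,z)=r,\qquad z[0]=0,
\]
has a smooth solution on $X$, and $\norm z_{E^s}\le C\Lambda^s\norm r_{E^s}$. The same holds with $z[T]=0$.
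\end{lemma}

\begin{proof}
Consider first $\square_gz+h_1z=r$. Since $h_1$ is uniformly bounded, Gr\"onwall's inequality gives $\norm z_{E^1}\le C\norm r_{E^0}$. By \eqref{eq:energy},
\[
\norm z_{E^{k+1}}\le C\Big(\norm r_{E^k}+\sum_{j\le k}\Lambda^{k-j}\norm z_{E^j}\Big).
\]
By induction, the solution operator $\mathcal S$ has norm $O(\Lambda^s)$ from $E^s$ to $E^{s+1}$. On a ball of radius $\rho\le1$ in $E^s$, the map $z\mapsto\mathcal S(r-\sum_{p\geq2}h_pz^p)$ has Lipschitz constant $O(\Lambda^{2s}\rho)$. It is thus a contraction of the ball of radius $2\norm{\mathcal Sr}_{E^s}$. The fixed point is smooth because $\mathcal S$ gains one derivative.
\end{proof}

\section{Oscillating waves in a tube}\label{sec:waves}

Fix a tube $\cT$. Let $I_+=\{1,\dots,m-1\}$ and $I_-=\{m,\dots,d\}$. Let $\mathbf e_i$ be the standard basis of $\Z^d$ and put $\sigma_\pm=-\sum_{i\in I_\pm}\mathbf e_i$. Choose $a\in\R^d$ with $a_i<0$ on $I_+$, $a_i>0$ on $I_-$, and
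\begin{equation}\label{eq:dio}
|\kappa\cdot a|\geq C^{-1}|\kappa|^{-d},\qquad\kappa\in\Z^d\setminus\{0\}.
\end{equation}
Almost every $a$ satisfies such an inequality. Let $l\in\R^d$ have only two non-zero entries, $l_1$ and $l_m$, and define
\[
\beta_i=\frac{l_i^2}{a_i},\qquad \omega(\kappa)=\kappa\cdot\beta-\frac{(\kappa\cdot l)^2}{\kappa\cdot a}.
\]
Then
\[
\omega(\sigma_+)=l_1^2\Big(\frac1{|a_1|}-\frac1{\sum_{I_+}|a_i|}\Big),\qquad
\omega(\sigma_-)=-l_m^2\Big(\frac1{|a_m|}-\frac1{\sum_{I_-}|a_i|}\Big).
\]
The brackets are positive because $m\geq3$. We can therefore fix $l$ so that
\begin{equation}\label{eq:omega}
\omega(j\mathbf e_i)=0,\qquad\omega(j\sigma_\pm)=\pm j,\qquad j\in\Z\setminus\{0\}.
\end{equation}

Let $b>0$ be a smooth solution of $c\,\p_\tau b=(\square_gy_1)b$. For $\lambda\geq1$ and a profile $V$ we set
\[
\Phi=\lambda^2y_1\,a+\lambda y_2\,l-\tau\beta,\qquad V^\lambda(x)=b(x)V(x,\Phi(x)).
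\]

\begin{lemma}\label{lem:wkb}
We have $\square_gV^\lambda=c\,\big((\lambda^2D+\lambda L_1+L_0)V\big)^\lambda$, where
\[
D=-(a\cdot\p_\theta)(\p_\tau-\beta\cdot\p_\theta)-(l\cdot\p_\theta)^2 .
\]
Here $L_0$ and $L_1$ are differential operators in $(x,\theta)$ of order at most two. Their coefficients are real, smooth, and independent of $\theta$ and $\lambda$.
\end{lemma}

\begin{proof}
With $W=bV$, the function $\square_gV^\lambda$ is the value at $\theta=\Phi$ of
\[
\square_gW-2\sum_ig(\nabla\Phi_i,\nabla\p_{\theta_i}W)+\sum_i(\square_g\Phi_i)\p_{\theta_i}W-\sum_{i,j}g(\nabla\Phi_i,\nabla\Phi_j)\p_{\theta_i}\p_{\theta_j}W .
\]
By \eqref{eq:tube}, the coefficients of $\lambda^4$ and $\lambda^3$ vanish. That of $\lambda^2$ is
\[
(\square_gy_1-c\,\p_\tau)(a\cdot\p_\theta)W+c\,(a\cdot\p_\theta)(\beta\cdot\p_\theta)W-c\,(l\cdot\p_\theta)^2W=cb\,DV.\qedhere
\]
\end{proof}

For $\kappa\ne0$ we have $(DV)_\kappa=-\ii(\kappa\cdot a)(\p_\tau-\ii\omega(\kappa))V_\kappa$. By \eqref{eq:omega},
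\begin{equation}\label{eq:kernel}
D\text{ annihilates all profiles of the form }\varphi(y,\theta_i)\text{ or }\varphi(y,\sigma_\pm\cdot\theta\pm\tau).
\end{equation}

Let $f\mapsto\tilde f$ be Seeley's extension \cite{Se} in the variable $\tau$, from $[0,1]$ to $\R$, cut off to a fixed compact subset of $(-1,2)$. It is real and linear, acts for each $y$ separately, and is bounded in every $C^j$ norm. For a profile $V$ of mean zero, define a profile $D^{-1}V$ of mean zero by
\[
(D^{-1}V)_\kappa(\tau,y)=\frac{\ii}{\kappa\cdot a}\int_0^\infty\e^{\ii\omega(\kappa)s}\,\tilde V_\kappa(\tau-s,y)\,ds .
\]
This is a right inverse of $D$, and it preserves real profiles. Differentiating under the integral sign and using \eqref{eq:dio}, we get
\begin{equation}\label{eq:Dinv}
\norm{(D^{-1}V)_\kappa}_{C^j}\le C_j|\kappa|^d\norm{V_\kappa}_{C^j}.
\end{equation}
It matters below that the power of $|\kappa|$ does not depend on $j$.

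The functions $\e^{\ii j\tau}$ with $j$ odd form an orthogonal basis on any interval of length $\pi>3$. Hence every $f\in C^\infty(\cT)$ has the expansion
\[
f=\sum_{j\text{ odd}}\hat f_j(y)\e^{\ii j\tau},\qquad\hat f_j=\frac1\pi\int\tilde f\e^{-\ii j\tau}d\tau .
\]
Let $\Pi_Kf$ be the sum of the terms with $|j|\le K$. Integration by parts gives, for $k\geq0$ and $k'\geq1$,
\begin{equation}\label{eq:fourier}
\norm{\hat f_j\e^{\ii j\tau}}_{C^k}\le C\norm f_{C^k},\qquad
\norm{f-\Pi_Kf}_{C^k}\le CK^{-k'}\norm f_{C^{k+k'+1}} .
\end{equation}

We now define the interacting waves. Given a cut-off function $\chi(y)$, let
\[
R=\chi\sum_{i=1}^d\sum_{j=1}^K\e^{\ii j\theta_i},\qquad
Sf=\sum_\pm\ \sum_{\substack{0<j\le K\\ j\text{ odd}}}\hat f_{\pm j}\,\e^{\ii j(\sigma_\pm\cdot\theta\pm\tau)} .
\]
Both profiles lie in the kernel of $D$, and their frequencies belong to
\[
\Gamma=\{j\mathbf e_i,\ j\sigma_\pm : j\geq1,\ 1\le i\le d\}.
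\]

\begin{lemma}[Resonance]\label{lem:res}
No sum of $p$ elements of $\Gamma$ vanishes if $1\le p<m$. If $\chi=1$ on $\supp f$, then
\[
\av{(\eps R+Sf)^p}=0\quad(1\le p<m),\qquad\av{(\eps R+Sf)^m}=m!\,\eps^{m-1}\Pi_Kf .
\]
\end{lemma}

\begin{proof}
A vanishing sum must contain a term $j\sigma_\pm$. It must then contain a multiple of $\mathbf e_i$ for each $i\in I_\pm$, so it has at least $m$ terms. If it has exactly $m$, they are $j\sigma_\pm$ and $j\mathbf e_i$, $i\in I_\pm$. These can be ordered in $m!$ ways, and each ordering contributes $\eps^{m-1}\hat f_{\pm j}\e^{\pm\ii j\tau}$.
\end{proof}

\section{Proof of the existence of exact sources: Theorem \ref{thm:source}}\label{sec:source}

In the first two steps the tube is fixed, and all norms are taken over $\cT$.

\subsection{Step 1: Approximate sources with polynomial bounds}

\begin{proposition}\label{prop:step}
There is an integer $B=B(m)\geq1$ with the following property. Let $J\geq1$ and $\mu\geq2$ be integers, let $0<\eps\le1$, and let $r_0\le\rho\le2r_0-1/\mu$. Suppose that $u,f\in C^\infty(\cT)$ satisfy
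\[
\norm u_{C^j}+\norm f_{C^j}\le A_j\mu^{j+1}\quad\text{for all }j,\qquad f=0\text{ for }|y|\geq\rho .
\]
Then there is $w\in C^\infty(\cT)$, vanishing for $|y|\geq\rho+1/\mu$, such that
\[
\norm w_{C^j}\le C_j\,\eps\,\mu^{B(j+1)}\quad\text{for all }j,\qquad
\norm{P(u+w)-P(u)-\eps^mf}_{C^0}\le C\mu^{-J}.
\]
The constants $C$ and $C_j$ depend only on $J$, the sequence $(A_j)$, $P$ and $\cT$.
\end{proposition}

\begin{proof}
Put
\[
K=\mu^2,\qquad\nu=\mu^{4m},\qquad\eta=\nu^{2m+1},\qquad\lambda=\eta^7 .
\]
Choose $\chi$ with $\chi=1$ for $|y|\le\rho$, $\chi=0$ for $|y|\geq\rho+1/\mu$, and $\norm\chi_{C^j}\le C_j\mu^j$. By Lemma~\ref{lem:wkb}, $P(u+V^\lambda)-P(u)-\eps^mf=c\,\cE(V)^\lambda$, where
\begin{gather*}
\cE(V)=(\lambda^2D+\lambda L_1+L_0)V+\cN(V)-h_0,\qquad h_0=\frac{\eps^mf}{cb},\\
\cN(V)=\sum_{p=1}^mF_pV^p,\qquad F_p=\frac{b^{p-1}}{c\,p!}\,\p_u^pF(x,u(x)).
\end{gather*}
The function $F_m$ does not depend on $u$ and has no zeros. For $h\in C^\infty(\cT)$ vanishing for $|y|>\rho$, let $Z(h)=\eps^{1-m}S(h/(m!F_m))$. Lemma~\ref{lem:res} gives
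\begin{equation}\label{eq:mean}
\av{\cN(\eps R+Z(h))}=F_m\Pi_K(h/F_m).
\end{equation}
Note that the right-hand side is linear in $h$.

\emph{A class of profiles.} If $\kappa\in\Z^d$ is a sum of $p$ elements of $\Gamma$ for some $1\le p<m$, let $o(\kappa)$ be the least such $p$. Otherwise let $o(\kappa)=m$. Then $o$ is subadditive, $o=1$ on $\Gamma$, and $o(0)=m$ by Lemma~\ref{lem:res}. For $\delta>0$ we write $V\prec\delta$ if the following hold, with constants of the kind allowed in the statement:
\begin{itemize}
\item $V=0$ for $|y|\geq\rho+1/\mu$;
\item $V_\kappa=0$ for $|y|>\rho$, unless $\kappa\neq0$ and all entries of $\kappa$ are non-negative;
\item $V_\kappa=0$ for $|\kappa|>CK$, and $\sum_\kappa\eps^{-o(\kappa)}\norm{V_\kappa}_{C^j}\le C_j\delta\mu^j$ for all $j$.
\end{itemize}
In particular $\av V=0$ for $|y|>\rho$. We have $\eps R\prec\nu$ and $h_0\prec\nu$, and the following rules hold.
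\begin{enumerate}
\item[(i)] If $V\prec\delta$ and $W\prec\delta'$, then $VW\prec\delta\delta'$. This uses the subadditivity of $o$, and that the frequencies allowed for $|y|>\rho$ are closed under addition.
\item[(ii)] If $V\prec\delta$, then $F_pV$, $L_0V$, $L_1V$ and $D^{-1}V^{\rm osc}$ are $\prec\nu\delta$. The respective losses are $\mu^{m-1}$, $K^2$, $K^2$ and, by \eqref{eq:Dinv}, $K^d$.
\item[(iii)] If $h\prec\delta$ is independent of $\theta$, then $Z(h)\prec\nu\delta$, and $h-F_m\Pi_K(h/F_m)\prec\mu^{-k}\delta$ for any fixed $k$. This follows from $o(0)=m$, \eqref{eq:fourier} and $K=\mu^2$.
\end{enumerate}
Let $V\prec\nu^2$, $W\prec\delta$ and $W'\prec\delta'$ with $\delta,\delta'\le1$. By (i) and (ii),
\begin{equation}\label{eq:diff}
\begin{gathered}
\cN(V)\prec\eta,\qquad\cN(V+W)-\cN(V)\prec\eta\delta,\\
\cN(V+W+W')-\cN(V+W)-\cN(V+W')+\cN(V)\prec\eta\delta\delta' .
\end{gathered}
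\end{equation}

\emph{Induction.} We construct profiles $V^{(i)}=\eps R+Z(h_i)+Y^{(i)}$ with $h_i\prec\nu$, $Y^{(i)}\prec\eta^{-5}$, $\av{Y^{(i)}}=0$ and
\begin{equation}\label{eq:ind}
\cE(V^{(i)})^{\rm osc}\prec\lambda^2\eta^{-6-i},\qquad\av{\cE(V^{(i)})}\prec\eta^{-6-i}.
\end{equation}
For $i=0$ take $Y^{(0)}=0$. Since $DV^{(0)}=0$, the oscillating part is $\prec\lambda\eta=\lambda^2\eta^{-6}$. The bound for the mean follows from \eqref{eq:mean} and (iii).

Suppose that \eqref{eq:ind} holds, and let
\[
Y=-\lambda^{-2}D^{-1}\cE(V^{(i)})^{\rm osc}\prec\eta^{-5-i}.
\]
Then
\[
\cE(V^{(i)}+Y)=\av{\cE(V^{(i)})}+(\lambda L_1+L_0)Y+\cN(V^{(i)}+Y)-\cN(V^{(i)}).
\]
The oscillating part of this profile is $\prec\lambda\eta^{-4-i}$, and its mean $h$ satisfies $h\prec\eta^{-4-i}$. Set $Y^{(i+1)}=Y^{(i)}+Y$ and $h_{i+1}=h_i-h$, so that $V^{(i+1)}=V^{(i)}+Y-Z(h)$. Since $DZ(h)=0$ and $Z(h)\prec\eta^{-3-i}$, we obtain
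\[
\cE(V^{(i+1)})^{\rm osc}\prec\lambda\eta^{-2-i}\le\lambda^2\eta^{-7-i}.
\]
The new mean is $h+\av{\cN(V^{(i+1)})-\cN(V^{(i)}+Y)}$. By \eqref{eq:diff}, deleting $Y^{(i+1)}$ from both arguments of $\cN$ changes it by a term $\prec\eta\cdot\eta^{-5}\cdot\eta^{-3-i}=\eta^{-7-i}$. By \eqref{eq:mean}, what remains is $h-F_m\Pi_K(h/F_m)$, and this is $\prec\eta^{-7-i}$ by (iii). The induction is complete.

Take $i=J+8$ and $w=(V^{(i)})^\lambda$. Then $\cE(V^{(i)})\prec\eta^{-J}$, which gives the bound for the error. Since $V^{(i)}\prec\nu^2$ and $o\geq1$, we have $\norm w_{C^j}\le C_j\eps\nu^2(K\lambda^2)^j$. The claim follows with $B$ defined by $\mu^B=K\lambda^2$.
\end{proof}

\subsection{Step 2: Removing the error}

\begin{proposition}\label{prop:exact}
Let $u,f\in C^\infty(\cT)$, with $f=0$ for $|y|\geq r_0$. There is $w\in C^\infty(\cT)$, vanishing for $|y|\geq3r_0/2$, such that $P(u+w)=P(u)+f$ in $\cT$.
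\end{proposition}

\begin{proof}
We will choose an integer $\Lambda_0\geq2$ and integers $s_k\to\infty$ with $s_0=0$ and $s_k\le s_{k+1}\le s_k+1$. Define
\begin{gather*}
\mu_k=\Lambda_k^2,\qquad\Lambda_{k+1}=\mu_k^B,\qquad\eps_k=\Lambda_{k+1}^{-s_k},\qquad\rho_k=r_0+\sum_{i<k}2/\mu_i,\\
J(s)=4B^2m(s+1)+2Bm+2m+1 .
\end{gather*}
We take $\Lambda_0$ so large that $\rho_k\le3r_0/2$ for all $k$. Starting from $u_0=u$, we construct $u_{k+1}=u_k+w_k$ so that $u_k=u$ for $|y|\geq\rho_k$, and so that the remaining source $f_k=P(u)+f-P(u_k)$ satisfies
\begin{equation}\label{eq:hyp}
\norm{f_k}_{C^0}\le\eps_k^m\mu_k,\qquad\norm{u_k}_{C^j}\le\Lambda_k^{j+2}\quad\text{for }j\le J(s_k)+2 .
\end{equation}

\emph{One step.} Assume \eqref{eq:hyp}, and write $s=s_k$ and $J=J(s)$. The constants $C(s)$ and $C_j(s)$ below may depend on $u$ and $f$, but not on $k$, $\Lambda_0$ or the sequence $(s_i)$.

Extend $u_k$ to $\R^{n+1}$ by Seeley's method in $\tau$ and in $|y|$. Extend $f_k$ by the same method in $\tau$ and by zero in $y$. Fix a kernel supported in the unit ball, with integral one and vanishing moments of orders $1,\dots,J-1$. Let $\bar u$ and $\bar f$ be the mollifications of $u_k$ and $f_k$ by this kernel at scale $1/\mu_k$. Then
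\[
\norm{\bar u}_{C^j}+\eps_k^{-m}\norm{\bar f}_{C^j}\le C_j(s)\mu_k^{j+1}\quad\text{for all }j .
\]
The second bound in \eqref{eq:hyp} implies $\norm{f_k}_{C^J}\le C(s)\Lambda_k^{J+2m}$. Hence
\[
\norm{u_k-\bar u}_{C^0}+\norm{f_k-\bar f}_{C^0}\le C(s)\mu_k^{-J}\Lambda_k^{J+2m}=C(s)\Lambda_k^{2m-J}.
\]
Apply Proposition~\ref{prop:step} to $\bar u$ and $\eps_k^{-m}\bar f$, with the parameters $J$, $\mu_k$, $\eps_k$ and $\rho=\rho_k+1/\mu_k$. We get $w_k$, vanishing for $|y|\geq\rho_{k+1}$, with
\begin{equation}\label{eq:wk}
\norm{w_k}_{C^j}\le C_j(s)\,\eps_k\Lambda_{k+1}^{j+1}\quad\text{for all }j .
\end{equation}
The new source is
\begin{align*}
f_{k+1}={}&(f_k-\bar f)-\big[P(\bar u+w_k)-P(\bar u)-\bar f\,\big]\\
&-\big[F(x,u_k+w_k)-F(x,\bar u+w_k)\big]+\big[F(x,u_k)-F(x,\bar u)\big].
\end{align*}
Since $\eps_{k+1}^m\geq\Lambda_k^{-4B^2m(s+1)}$, the choice of $J$ gives
\begin{equation}\label{eq:fk}
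\norm{f_{k+1}}_{C^0}\le C'(s)\big(\Lambda_k^{2m-J}\Lambda_{k+1}^m+\mu_k^{-J}\big)\le C(s)\Lambda_k^{-1}\eps_{k+1}^m .
\end{equation}

\emph{Choice of the parameters.} Let $Q(s)$ be a non-decreasing function that bounds $\norm f_{C^0}$, $\norm u_{C^j}$ and the constants $C_j(s')$ and $C(s')$ in \eqref{eq:wk} and \eqref{eq:fk}, for all $s'\le s$ and $j\le J(s)+2$. Take $\Lambda_0\geq Q(0)$. The sequence $\Lambda_k/(k+1)$ is non-decreasing and unbounded, so we may let $s_k\to\infty$ so slowly that
\[
(k+1)Q(s_k)\le\Lambda_k\quad\text{for all }k .
\]
Then \eqref{eq:hyp} holds for $k=0$. Its first part is propagated by \eqref{eq:fk}. For the second part, \eqref{eq:wk} at the earlier steps gives
\[
\norm{u_k}_{C^j}\le\norm u_{C^j}+\sum_{i<k}C_j(s_i)\Lambda_{i+1}^{j+1}\le(k+1)Q(s_k)\Lambda_k^{j+1}\le\Lambda_k^{j+2}
\]
for $j\le J(s_k)+2$. Thus the construction never stops.

For fixed $j$ and large $k$ we have $\norm{w_k}_{C^j}\le\Lambda_{k+1}^{j+2-s_k}$. Hence $w=\sum_kw_k$ converges in $C^\infty(\cT)$. As $f_k\to0$, it solves the equation.
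\end{proof}

\subsection{Step 3: From one tube to the hull}

\begin{proof}[Proof of Theorem~\ref{thm:source}]
The support of $f$ lies in some $\cO_j$, and we use induction on $j$. For $j=0$ take $w=0$. Let $f\in C_c^\infty(\cO_{j+1})$. By Lemma~\ref{lem:tube}, applied to $\cO_j$, we can write $f=f_1+\dots+f_A$, where each $f_i$ is smooth and supported in the core of a tube in $\cO_{j+1}$ with ends in $\cO_j$.

Apply Proposition~\ref{prop:exact} to $u$ and $f_1$. Multiply the resulting function by a cut-off $\zeta(\tau)\in C_c^\infty((0,1))$ that equals $1$ except very near the ends. This gives $w_1\in C_c^\infty(\cO_{j+1})$ with
\[
P(u+w_1)-P(u)-f_1\in C_c^\infty(\cO_j).
\]
Repeat this with $u+w_1$ and $f_2$, and so on. For $w'=w_1+\dots+w_A$, the function $f'=P(u)+f-P(u+w')$ belongs to $C_c^\infty(\cO_j)$. The induction hypothesis, applied to $u+w'$ and $f'$, finishes the proof.
\end{proof}

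\section{Proof of the control condition: Theorem \ref{thm:sharp}}\label{sec:sharp}

Since $M$ is closed, the light rays parametrized by $t$ form a compact family. It follows that $S^{(j)}$ is compact whenever $S$ is.

\subsection{Step 1: Regularity outside the hull}

\begin{lemma}\label{lem:reg}
Let $S\subset\cO$ be compact and let $s\geq0$ be an integer. Consider a family of trajectories $u$ with $\supp P(u)\subset S$. Assume that it is bounded in $L^\infty(X)$, and that $u[0]$ and $u[T]$ are bounded in $\cD^s$. Then $u$ and $\square_gu$ are bounded in $H^s_{\rm loc}(X\setminus S^{(s)})$.
\end{lemma}

\begin{proof}
We show that both are bounded in $H^j_{\rm loc}(X\setminus S^{(j)})$ for $j=0,\dots,s$. Outside $S$ we have $\square_gu=-F(x,u)$, and $H^j\cap L^\infty$ is an algebra. So the bound for $u$ implies that for $\square_gu$. The case $j=0$ is clear.

Assume the claim for some $j<s$. The energy estimate bounds $u$ in $H^{j+1}$ near $t=0$ and near $t=T$. Let $x\notin S^{(j+1)}$ be an interior point of $X$. Each light ray through $x$ avoids $S^{(j)}$ in at least one time direction, since otherwise $x$ would lie on a light segment with both ends in $S^{(j)}$.

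We use H\"ormander's theorem \cite[Theorem 26.1.4]{Ho}: if $\square_gu$ is microlocally in $H^j$ along a null bicharacteristic segment, and $u$ is microlocally in $H^{j+1}$ at one of its points, then the same is true of $u$ at all of its points. Thus $u$ is microlocally in $H^{j+1}$ at every lightlike covector over $x$. At the other covectors this follows from elliptic regularity. Hence $u\in H^{j+1}_{\rm loc}(X\setminus S^{(j+1)})$. This implication is linear in $u$, so the closed graph theorem makes the bound uniform.
\end{proof}

\subsection{Step 2: Necessity}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(a)]
Let the light ray $\gamma$ miss $\cH(\cO)$, and fix the final state. For compact $S\subset\cO$ and $k\geq1$, let $\mathcal A$ be the set of initial states of the trajectories that have this final state and satisfy $\supp P(u)\subset S$ and $\norm u_{L^\infty}\le k$. Countably many sets $\mathcal A$ cover the set in question. We show that each is nowhere dense.

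Otherwise $\mathcal A$ is dense in a set $\mathcal B$ consisting of all states in an open ball of $\cD^s$, for some integer $s\geq2$. The compact set $S^{(s)}\subset\cH(\cO)$ is disjoint from $\gamma$. Take Gaussian beams $z_\lambda$ of frequency $\lambda$ along $\gamma$, see \cite{Ra82} or \cite[Section 3]{LLPT}. They can be chosen with support in a fixed compact subset of $X\setminus S^{(s)}$, and so that
\[
\norm{\square_gz_\lambda}_{L^2(X)}\lesssim\lambda^{-s},\qquad
\norm{z_\lambda(t)}_{H^j(M)}\asymp\lambda^j,\qquad
\norm{\p_tz_\lambda(t)}_{H^j(M)}\lesssim\lambda^{j+1}
\]
for $j\in\Z$, uniformly in $t\in[0,T]$.

Let $u$ be one of the trajectories above, with $u[0]\in\mathcal A\cap\mathcal B$. Lemma~\ref{lem:reg} gives
\[
\int_X(z_\lambda\square_gu-u\,\square_gz_\lambda)\,dV_g=O(\lambda^{-s}),
\]
uniformly in $u$. In Green's formula the term at $t=T$ is also $O(\lambda^{-s})$, because the final state is smooth and fixed. Therefore
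\[
\Big|\int_{\{t=0\}}\big(z_\lambda\p_tu-u\,\p_tz_\lambda\big)\alpha^{-1/2}\,dV_h\Big|\le C\lambda^{-s}.
\]
By density this holds for all $u[0]\in\mathcal B$. Varying the second component of $u[0]$, we get $\norm{z_\lambda(0)}_{H^{1-s}}\lesssim\lambda^{-s}$. This is false for large $\lambda$.
\end{proof}

\subsection{Step 3: Sufficiency}

The next result is a version of the usual local controllability under the geometric control condition. Its proof, which follows \cite{DL,LLTT}, is in Appendix~\ref{app:gcc}.

\begin{proposition}\label{prop:gcc}
Let $g=-dt^2+h$ with $h$ independent of $t$, and let $F=q_mu^m$. Suppose that every light ray meets the open set $\mathcal Q\subset(0,T)\times M$. Then any two states in some neighbourhood of zero in $C^\infty(M)^2$ are joined by a smooth $\mathcal Q$-trajectory.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(b)]
The condition is necessary by part (a) and Baire's theorem. Since $h$ has no conjugate points, every light segment is regular and $\cH(\cO)=\Hr(\cO)$. Sufficiency follows from Proposition~\ref{prop:gcc} with $\mathcal Q=\cH(\cO)$, and from Corollary~\ref{cor:hull}.
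\end{proof}

\section{Proof for real solutions: Theorem \ref{thm:real}}\label{sec:real}

In this section functions and profiles are real. Let $u_*$ be the given smooth $\cO_1$-trajectory, and choose a slab $\Sigma=[t_0-\delta,t_0+\delta]\times M\subset\cO_1$. Cover $\Sigma\cup\supp P(u_*)$ by the cores of tubes $\cT_1,\dots,\cT_A\subset\cO_1$ with ends in $\cO$. Choose smooth functions $\pi_i$, compactly supported in the cores, whose sum is $1$ on this set.

On each tube fix a cut-off $\chi(y)\in C_c^\infty(\{|y|<2r_0\})$ that equals $1$ for $|y|\le r_0$. Fix also $\zeta(\tau)\in C_c^\infty((0,1))$ that equals $1$ on $\supp\pi_i$. We choose the functions $\zeta$ so that all the sets $\{\zeta\neq1\}\subset\cT_i$ lie in one compact set $\mathcal K\subset\cO$. We write $f\equiv f'$ if $f-f'$ is supported in $\mathcal K$. Finally, let $X_0=[t_1,t_2]\times M$, with $0<t_1<t_2<T$, contain all the tubes.

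\subsection{Step 1: Changing the non-linearity}

Let $\mathcal G$ be the set of polynomials $G(x,u)$ of degree $m$ in $u$ that have coefficients in $C^\infty(X)$, have leading coefficient $q_m$, and equal $F$ outside $X_0$. Put $P_G(u)=\square_gu+G(x,u)$.

Let $G,G'\in\mathcal G$ and $\eps\in[0,\infty]$. We say that $G'$ \emph{reproduces $G$ at cost $\eps$} if for every $u\in C^\infty(X)$ there are $u_k\in C^\infty(X)$, equal to $u$ outside $X_0$, such that
\[
\limsup_{k\to\infty}\norm{u_k-u}_{C^0}\le\eps,\qquad P_{G'}(u_k)\equiv P_G(u)+e_k,
\]
where $\supp e_k\subset\Sigma$ and $e_k\to0$ in $C^\infty(X)$. By a diagonal argument this relation is transitive, and the costs add.

We will repeatedly \emph{move a source to $\Sigma$}, in the following sense. Let $r$ be supported in $X_0$, and let $z_-$ and $z_+$ solve $\square_gz+H(x,z)=r$ with $z_-[0]=0$ and $z_+[T]=0$, where $H$ is as in Lemma~\ref{lem:stab}. Use a fixed cut-off in $t$ to glue them into a function $z$ that equals $z_-$ before $\Sigma$ and $z_+$ after $\Sigma$. Then $z$ vanishes outside $X_0$, and $\square_gz+H(x,z)-r$ is supported in $\Sigma$.

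\begin{lemma}\label{lem:closed}
Let $G_k\to G$ in $\mathcal G$, with convergence of the coefficients in $C^\infty(X)$. For every $u\in C^\infty(X)$ and all large $k$ there are $z_k$, supported in $X_0$, such that $e_k=P_{G_k}(u+z_k)-P_G(u)$ is supported in $\Sigma$, and $z_k,e_k\to0$ in $C^\infty(X)$. Consequently, if $G'$ reproduces every $G_k$ at cost $\eps$, then it reproduces $G$ at cost $\eps$.
\end{lemma}

\begin{proof}
Move $r=G(x,u)-G_k(x,u)$ to $\Sigma$, using Lemma~\ref{lem:stab} with $\Lambda=1$ and $H=G_k(x,u+z)-G_k(x,u)$. The last claim follows by a diagonal argument.
\end{proof}

\subsection{Step 2: Averaging}

In this step and the next we fix one of the tubes, $\cT=\cT_i$.

\begin{lemma}\label{lem:avg}
Let $G(x,\theta,u)$ be a polynomial of degree $m$ in $u$. Assume that its coefficients are trigonometric polynomials in $\theta$, smooth in $x\in X$, and independent of $\theta$ outside a compact subset of the interior of $\cT$. Let $V$ be a profile that vanishes near $|y|=2r_0$, with $\av V=0$ and $DV=0$. Put
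\[
\bar G(x,u)=\av{G(x,\theta,u+\zeta bV)} .
\]
For every $u\in C^\infty(X)$ there are a sequence $\lambda\to\infty$ and $u_\lambda\in C^\infty(X)$, equal to $u$ outside $X_0$, such that
\[
\norm{u_\lambda-u-\zeta V^\lambda}_{C^0}\to0,\qquad
\square_gu_\lambda+G(x,\Phi,u_\lambda)\equiv\square_gu+\bar G(x,u)+e_\lambda ,
\]
where $\supp e_\lambda\subset\Sigma$ and $e_\lambda\to0$ in $C^\infty(X)$.
\end{lemma}

\begin{proof}
We look for a formal series $U=\sum_{j\geq0}\lambda^{-j}(u^{(j)}+\zeta bV^{(j)})$, where $u^{(0)}=u$, $V^{(0)}=V$, the functions $u^{(j)}$ are independent of $\theta$, and $\av{V^{(j)}}=0$. Write $G(x,\theta,U)=\sum_j\lambda^{-j}G^{(j)}$. Terms with a negative index are zero. For $j\geq1$ we first define $V^{(j)}$ by applying $D^{-1}$ to solve
\[
DV^{(j)}+L_1V^{(j-1)}+L_0V^{(j-2)}+(cb)^{-1}(G^{(j-2)})^{\rm osc}=0 .
\]
By induction these profiles vanish near $|y|=2r_0$. Next, $\av{G^{(j)}}$ is the sum of $\p_u\bar G(x,u)u^{(j)}$ and a known function supported in $X_0$. We move that function to $\Sigma$. No smallness is needed here, since the equation for $u^{(j)}$ is linear. This gives $u^{(j)}$, supported in $X_0$, for which $e^{(j)}=\square_gu^{(j)}+\av{G^{(j)}}$ is supported in $\Sigma$.

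Truncate the series after the term $j=J$, set $\theta=\Phi$, and call the result $\tilde u_\lambda$. By Lemma~\ref{lem:wkb},
\[
\square_g\tilde u_\lambda+G(x,\Phi,\tilde u_\lambda)\equiv\square_gu+\bar G(x,u)+\sum_{j=1}^J\lambda^{-j}e^{(j)}-r_\lambda ,
\]
where $\supp r_\lambda\subset X_0$ and $\norm{r_\lambda}_{C^k}=O(\lambda^{1-J+2k})$. The terms omitted here contain $[\square_g,\zeta]$ or $(1-\zeta)(G^{(j)})^{\rm osc}$, so they are smooth and supported in $\mathcal K$.

The polynomial $H=G(x,\Phi,\tilde u_\lambda+z)-G(x,\Phi,\tilde u_\lambda)$ satisfies the hypothesis of Lemma~\ref{lem:stab} with $\Lambda=\lambda^2$. We move $r_\lambda$ to $\Sigma$ and add the resulting function $z$ to $\tilde u_\lambda$. For any given $k$, both $z$ and the total error in $\Sigma$ tend to zero in $C^k$ as $\lambda\to\infty$, provided that $J$ is large enough. A diagonal sequence has the required properties.
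\end{proof}

In particular, for $G\in\mathcal G$ and $V$ as in the lemma,
\begin{equation}\label{eq:repr}
G\text{ reproduces }\av{G(x,u+\zeta bV)}\text{ at cost }\sup|\zeta bV| .
\end{equation}

\subsection{Step 3: Real interacting waves}

Let $f$ be smooth and supported in $\supp\pi_i$, let $h=f/(m!\,q_mb^m)$, and let $\eps>0$. Summing over odd $j$ with $|j|\le K$, define
\[
p_K(\vartheta)=\sum j^{-2}\e^{\ii j\vartheta},\qquad
s_K(y,\vartheta)=\eps^{1-m}\sum j^{2m-2}\,\hat h_j(y)\e^{\ii j\vartheta}.
\]
These functions are real, and they change sign when $\vartheta$ is shifted by $\pi$. Uniformly in $K$,
\begin{equation}\label{eq:sK}
|p_K|\le C,\qquad|s_K|\le C\eps^{1-m}\norm f_{C^{2m}}.
\end{equation}
Let $\psi(y,\vartheta)$ be a trigonometric polynomial in $\vartheta$ of mean zero, to be chosen, and put
\[
V=\eps\chi\sum_{k\in I_+}p_K(\theta_k)+s_K(y,\sigma_+\cdot\theta+\tau)+\eps\chi\,\psi(y,\theta_d).
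\]
By \eqref{eq:kernel}, $DV=0$.

Regard $\theta_1,\dots,\theta_d$ as independent uniform random angles. Let $V^*$ be obtained from $V$ by replacing $\sigma_+\cdot\theta+\tau$ with one more independent uniform angle. Any $m-1$ of the $m$ angles $\theta_1,\dots,\theta_{m-1},\sigma_+\cdot\theta+\tau$, together with $\theta_d$, are independent. Hence a monomial of degree at most $m$ in the summands of $V$ has the same mean for $V$ and for $V^*$, unless it is the product of the first $m$ summands. That product has mean $\Pi_Kh$ for $V$ and mean zero for $V^*$. So for $G\in\mathcal G$,
\begin{equation}\label{eq:realmean}
\av{G(x,u+\zeta bV)}=\E\,G(x,u+\zeta bV^*)+f_K,\qquad f_K=m!\,q_m(\zeta b)^m\Pi_Kh .
\end{equation}
Here $\E$ is the expectation, and $f_K\to f$ in $C^\infty(X)$ as $K\to\infty$.

\begin{lemma}[Large sources]\label{lem:large}
Every $G\in\mathcal G$ reproduces $G+f$ at cost $\infty$.
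\end{lemma}

\begin{proof}
Take $\eps=1$ and $\psi=0$. The law of $V^*$ is symmetric and $m$ is odd, so $q_m\av{(\zeta bV)^m}=f_K$. To suppress the lower moments, let $\varphi$ be a trigonometric polynomial in one variable and set
\[
G^\varphi(x,\theta,u)=\sum_{p=0}^m\frac{\varphi(\theta_2)^p}{p!}\,\av{(\zeta bV)^p}\,\p_u^pG(x,u).
\]
Since $l_2=0$, the phase $\Phi_2=\lambda^2a_2y_1$ depends only on $y$. For fixed $\lambda$, the profile $\varphi(\Phi_2)V$ therefore lies in the kernel of $D$. By \eqref{eq:repr}, $G$ reproduces $G^\varphi(x,\Phi,u)$ for each $\lambda$. Now apply Lemma~\ref{lem:avg} to $G^\varphi$ and the zero profile. A diagonal argument shows that $G$ reproduces $\av{G^\varphi}$.

Let $\varphi$ run through the Fej\'er kernels, normalized by $\av{\varphi^m}=1$. Then $\av{\varphi^p}\to0$ for $1\le p<m$, and so $\av{G^\varphi}\to G+f_K$. Two applications of Lemma~\ref{lem:closed} finish the proof.
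\end{proof}

Let $p_\infty=\lim p_K$, and define the bounded random variable
\[
\xi=\sum_{k\in I_+}p_\infty(\theta_k)+\cos\theta_d .
\]
Let $b_i\in C^\infty(X)$ be the function $\zeta\chi b$ on $\cT_i$, extended by zero.

\begin{lemma}[Small sources]\label{lem:small}
There are $\delta_0,C_0>0$, independent of $G$, $f$ and $\eps$, with the following property. If $\norm f_{C^{2m}}\le\delta_0\eps^m$, then every $G\in\mathcal G$ reproduces
\[
\E\,G(x,u+\eps b_i\xi)+f
\]
at cost $C_0\eps$.
\end{lemma}

\begin{proof}
We use $\psi$ to compensate for the moments of $s_K$. For $v\in\R^m$ let
\[
\psi_v(\vartheta)=\cos\vartheta+\sum_{k=1}^mv_k\cos^{k-1}\vartheta .
\]
At $v=0$, the map $v\mapsto(\av{\psi_v^p})_{p=1}^m$ has the Jacobian matrix $p\av{\cos^{p-1}\vartheta\,\cos^{k-1}\vartheta}$. Up to the factors $p$, this is the Gram matrix of linearly independent functions, so it is invertible. By \eqref{eq:sK}, $|s_K/\eps|\le C\delta_0$. If $\delta_0$ is small, the implicit function theorem gives a smooth $v(y)$ such that, for independent angles $\vartheta$ and $\vartheta'$,
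\[
\psi_{v(y)}(\vartheta)+s_K(y,\vartheta')/\eps\quad\text{and}\quad\cos\vartheta
\]
have the same moments of orders $1,\dots,m$. Moreover $|v|\le1$, and $v(y)=0$ where $s_K(y,\cdot)=0$. The first moment shows that $\psi_{v(y)}$ has mean zero.

Take $\psi=\psi_{v(y)}$. Then $|\zeta bV|\le C_0\eps$. Since $s_K=0$ where $\chi\ne1$, the right-hand side of \eqref{eq:realmean} equals $\E\,G(x,u+\eps b_i\xi_K)+f_K$, where $\xi_K$ is defined like $\xi$ with $p_K$ in place of $p_\infty$. Let $K\to\infty$, and use \eqref{eq:repr} and Lemma~\ref{lem:closed}.
\end{proof}

\subsection{Step 4: The iteration}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Extend the indexing of $\pi_i$ and $b_i$ periodically, with period $A$. Let $\xi^{(i)}$ be independent copies of $\xi$, and define
\[
G_k(x,u)=\E\,F\Big(x,u+\sum_{i\geq k}2^{-i}b_i(x)\xi^{(i)}\Big).
\]
Then $G_k\in\mathcal G$, $G_k\to F$, and
\begin{equation}\label{eq:Gk}
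G_k(x,u)=\E\,G_{k+1}(x,u+2^{-k}b_k\xi).
\end{equation}
For all large $k$ we construct $u_k\in C^\infty(X)$, equal to $u_*$ outside $X_0$, such that
\begin{equation}\label{eq:state}
P_{G_k}(u_k)\equiv\sum_{i=k}^{k+A-1}f_{k,i},\qquad\supp f_{k,i}\subset\supp\pi_i,\qquad\norm{f_{k,i}}_{C^{2m}}<\delta_02^{-im}.
\end{equation}

By Lemma~\ref{lem:closed}, for some $k$ there is a smooth $u'$, equal to $u_*$ outside $X_0$, such that $f=P_{G_k}(u')$ is supported in $\Sigma\cup\supp P(u_*)$. Apply Lemma~\ref{lem:large} successively to $-\pi_1f,\dots,-\pi_Af$. By transitivity $G_k$ reproduces $G_k-f$. Hence there is $u_k$ with $P_{G_k}(u_k)\equiv e$, where $e$ is supported in $\Sigma$ and is as small as we wish. Then \eqref{eq:state} holds with $f_{k,i}=\pi_ie$.

Suppose that \eqref{eq:state} holds. By Lemma~\ref{lem:small} and \eqref{eq:Gk}, $G_{k+1}$ reproduces $G_k-f_{k,k}$ at cost $C_02^{-k}$. So there is $u_{k+1}$ with
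\[
\norm{u_{k+1}-u_k}_{C^0}\le(C_0+1)2^{-k},\qquad P_{G_{k+1}}(u_{k+1})\equiv\sum_{i=k+1}^{k+A-1}f_{k,i}+e,
\]
where again $e$ is supported in $\Sigma$ and arbitrarily small. Put $f_{k,k+A}=0$ and $f_{k+1,i}=f_{k,i}+\pi_ie$ for $k<i\le k+A$. The inequalities in \eqref{eq:state} are strict, so they hold for $k+1$ if $e$ is small enough.

The functions $u_k$ converge uniformly to a continuous $u$, and $u=u_*$ outside $X_0$. Passing to the limit in \eqref{eq:state} shows that $P(u)=0$ in the sense of distributions outside $\mathcal K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
By local existence, $u_-$ and $u_+$ extend slightly beyond $t=T/2$. Glue them by a cut-off in $t$. This gives $u_*\in C^\infty(X)$ with $P(u_*)$ supported in an arbitrarily thin slab around $\{T/2\}\times M$. By Lemma~\ref{lem:return}, we may apply Corollary~\ref{cor:hull} in case (a) and Theorem~\ref{thm:real} in case (b).
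\end{proof}

\appendix

\section{Proofs of the geometric lemmas}\label{app:geo}

\begin{proof}[Proof of Lemma~\ref{lem:tube}]
The given point $x_0$ is an interior point of a regular segment $\gamma(s)=\exp_x(s\xi)$ with ends in $\cO$. If $x_0\in\cO$, a short segment will do. Choose $s_1>0$ so small that $\gamma(s_1)$ lies in $\cO$ and precedes $x_0$.

Let $z(\rho)$ be a timelike curve with $z(0)=x$, and consider the map $(\rho,v)\mapsto\exp_{z(\rho)}v$, where $v$ is lightlike at $z(\rho)$. By regularity and the Gauss lemma, its differential at $(0,s\xi)$ maps the tangent space of the light cone onto $\dot\gamma(s)^\perp$. Varying $\rho$ gives a variation of $\gamma$ through lightlike geodesics. Its Jacobi field $Y$ satisfies $g(Y,\dot\gamma)=g(\dot z(0),\xi)\ne0$. So the map is a local diffeomorphism at $(0,s\xi)$ for $s_1\le s\le1$. Since $\gamma$ is injective, it is a diffeomorphism near this compact set.

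Thus $\rho$ is a smooth function near $\gamma([s_1,1])$, and its level sets are pieces of light cones. The field $\nabla\rho$ is lightlike and tangent to $\gamma$. Choose flow coordinates $(s',y)$ in which $\nabla\rho=\p_{s'}$, $y_1=\rho$, and $\gamma([s_1,1])=\{y=0,\ 0\le s'\le L\}$. The vector $\nabla y_2$ is orthogonal to $\nabla y_1$ and not parallel to it, so $c>0$. Put $\tau=\frac12\int_0^{s'}c$, after multiplying $y_2$ by a constant so that $\tau(L,0)=1$. Then \eqref{eq:tube} holds. For small $r_0$ the tube lies in $\cO_1$ and its ends lie in $\cO$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:return}]
Let $U_1\subset M$ be the union of the geodesic segments of $h$ with both ends in $U$, and let $U_2$ be obtained from $U_1$ in the same way. These sets are open. By compactness of $M$ and invariance under time translations, it suffices to prove $U_2=M$ in the first case and $U_1=M$ in the second.

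Let $W\subset M$ be open and non-empty. The unit vectors over $U$ whose geodesics later meet $W$ form a non-empty open set. By Poincar\'e recurrence, almost all of these geodesics return to $U$ at arbitrarily late times. Hence $U_1$ is dense. For any $x\in M$, the vectors $v$ with $\exp_xv\in U_1$ and $\exp_x(-v)\in U_1$ are then dense near $0\in T_xM$. Thus $U_2=M$.

Now let the curvature be non-positive. Work in the universal cover, where $\exp_x$ is a diffeomorphism that does not decrease distances. For a unit vector $v$ and $L>0$, the point $\exp_x(Lv)$ is within distance $\operatorname{diam}M$ of a point $\exp_xv'$ lying over $U$. Hence $|v'-Lv|\le\operatorname{diam}M$. Letting $L\to\infty$, we see that the directions at $x$ whose geodesics meet $U$ form an open dense set. This set intersects its negative, so $x\in U_1$.
\end{proof}

\section{Proof of Proposition~\ref{prop:gcc}}\label{app:gcc}

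By compactness there is a real $\chi\in C_c^\infty(\mathcal Q)$ such that every light ray meets $\{\chi\neq0\}$. Given a solution of $\square_gz=0$, let $v$ solve $\square_gv=\chi^2z$ with $v[T]=0$, and put $\mathcal Mz[0]=v[0]$. We claim that $\mathcal M:\cD^s\to\cD^{s+1}$ is an isomorphism for every $s$.

Let $A$ be the sum of $\sqrt{-\Delta_h}$ and the projection onto the constants. Write Cauchy data as $(z_++z_-,\ii A(z_+-z_-))$. By Duhamel's formula, the two components of $\mathcal Mz[0]$ are, modulo smoothing operators,
\[
\mp(2\ii A)^{-1}\int_0^T\e^{\mp\ii tA}\chi^2\big(\e^{\ii tA}z_++\e^{-\ii tA}z_-\big)\,dt .
\]
As in \cite{DL}, integration by parts in $t$ shows that the off-diagonal terms are smoothing, since $\chi$ has compact support in $t$. By Egorov's theorem, the diagonal integrals are self-adjoint pseudodifferential operators of order zero. Their principal symbols are the integrals of $\chi^2$ over light rays, which are positive. So $\mathcal M$ is Fredholm of index zero, and its kernel consists of smooth data.

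If $\mathcal Mz[0]=0$, then $\int\chi^2|z|^2=\int\bar z\,\square_gv=0$. The kernel thus consists of the free waves that vanish on the open set $\{\chi\ne0\}$. As observed in \cite{LLTT}, this finite-dimensional space is invariant under $\p_t$. If it were non-trivial, it would contain a wave $\e^{\sigma t}\phi$, where $\phi$ is an eigenfunction of $\Delta_h$ that vanishes on an open set. Elliptic unique continuation excludes this, and the claim follows.

Fix an integer $s>(n+1)/2$. For small $z[0]\in\cD^s$ and small prescribed $u[T]\in\cD^{s+1}$, the equation $P(u)=\chi^2z$ has a solution $u\in E^{s+1}$ that depends smoothly on these data. We have
\[
u[0]=\mathcal Mz[0]+u'[0],\qquad\text{where }\ \square_gu'=-q_mu^m,\quad u'[T]=u[T].
\]
At zero data, the derivative of $u[0]$ with respect to $z[0]$ is $\mathcal M$. By the implicit function theorem, $z[0]$ can be chosen to give any small $u[0]\in\cD^{s+1}$.

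Suppose that $u[0]$ and $u[T]$ are smooth. Then $u'\in E^{s+2}$ by \eqref{eq:energy}. Hence $z[0]\in\cD^{s+1}$ and $u\in E^{s+2}$. Repeating this argument shows that $z$ and $u$ are smooth. \qed

\begin{thebibliography}{99}\small

\bibitem{AS} A. Agrachev and A. Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, \emph{J. Math. Fluid Mech.} 7 (2005).

\bibitem{AFO} S. Alexakis, A. Feizmohammadi and L. Oksanen, Lorentzian Calder\'on problem under curvature bounds, \emph{Invent. Math.} 229 (2022).

\bibitem{AB} S. Alinhac and M. S. Baouendi, A non uniqueness result for operators of principal type, \emph{Math. Z.} 220 (1995).

\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, \emph{SIAM J. Control Optim.} 30 (1992).

\bibitem{Be} M. Belishev, An approach to multidimensional inverse problems for the wave equation, \emph{Dokl. Akad. Nauk SSSR} 297 (1987).

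\bibitem{BG} N. Burq and P. G\'erard, Condition n\'ecessaire et suffisante pour la contr\^olabilit\'e exacte des ondes, \emph{C. R. Acad. Sci. Paris} 325 (1997).

\bibitem{Co} J.-M. Coron, \emph{Control and Nonlinearity}, Amer. Math. Soc., 2007.

\bibitem{DL} B. Dehman and G. Lebeau, Analysis of the HUM control operator and exact controllability for semilinear waves in uniform time, \emph{SIAM J. Control Optim.} 48 (2009).

\bibitem{DLZ} B. Dehman, G. Lebeau and E. Zuazua, Stabilization and control for the subcritical semilinear wave equation, \emph{Ann. Sci. \'Ecole Norm. Sup.} 36 (2003).

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi, Dissipative continuous Euler flows, \emph{Invent. Math.} 193 (2013).

\bibitem{FO} S. Filippas and L. Oksanen, Stability for a formally determined Lorentzian inverse problem, arXiv:2610.10413.

\bibitem{HUZ} P. Hintz, G. Uhlmann and J. Zhai, An inverse boundary value problem for a semilinear wave equation on Lorentzian manifolds, arXiv:2005.10447.

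\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators IV}, Springer, 1985.

\bibitem{Hu} J. K. Hunter, Transverse diffraction of nonlinear waves and singular rays, \emph{SIAM J. Appl. Math.} 48 (1988).

\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, Diffractive nonlinear geometric optics with rectification, \emph{Indiana Univ. Math. J.} 47 (1998).

\bibitem{JL13} R. Joly and C. Laurent, Stabilization for the semilinear wave equation with geometric control condition, \emph{Anal. PDE} 6 (2013).

\bibitem{JL20} R. Joly and C. Laurent, Decay of semilinear damped wave equations: cases without geometric control condition, \emph{Ann. H. Lebesgue} 3 (2020).

\bibitem{KLU} Y. Kurylev, M. Lassas and G. Uhlmann, Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations, \emph{Invent. Math.} 212 (2018).

\bibitem{LLPoT} M. Lassas, T. Liimatainen, V. Pohjola and T. Tyni, Gaussian beam interactions and inverse source problems for nonlinear wave equations, arXiv:2510.11494.

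\bibitem{LLPT} M. Lassas, T. Liimatainen, L. Potenciano-Machado and T. Tyni, Stability estimates for inverse problems for semi-linear wave equations on Lorentzian manifolds, arXiv:2106.12257.

\bibitem{LLTT} J. Le Rousseau, G. Lebeau, P. Terpolilli and E. Tr\'elat, Geometric control condition for the wave equation with a time-dependent observation domain, \emph{Anal. PDE} 10 (2017).

\bibitem{Me} G. M\'etivier, Counterexamples to Holmgren's uniqueness for analytic non linear Cauchy problems, \emph{Invent. Math.} 112 (1993).

\bibitem{Na} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954).

\bibitem{ORS} L. Oksanen, Rakesh and M. Salo, Semiglobal uniqueness for the Lorentzian Calder\'on problem, arXiv:2608.13116.

\bibitem{Ra} J. Ralston, Solutions of the wave equation with localized energy, \emph{Comm. Pure Appl. Math.} 22 (1969).

\bibitem{Ra82} J. Ralston, Gaussian beams and the propagation of singularities, in \emph{Studies in Partial Differential Equations}, Math. Assoc. America, 1982.

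\bibitem{RT} J. Rauch and M. Taylor, Exponential decay of solutions to hyperbolic equations in bounded domains, \emph{Indiana Univ. Math. J.} 24 (1974).

\bibitem{Se} R. T. Seeley, Extension of $C^\infty$ functions defined in a half space, \emph{Proc. Amer. Math. Soc.} 15 (1964).

\bibitem{Ta} D. Tataru, Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem, \emph{Comm. Partial Differential Equations} 20 (1995).

\bibitem{ZZ} X. Zhang and E. Zuazua, Exact controllability of the semi-linear wave equation, in \emph{Unsolved Problems in Mathematical Systems and Control Theory}, Princeton Univ. Press, 173--178.

\bibitem{NLS} \emph{Small-time global controllability of NLS on torus with localized internal control}, arXiv:2612.33071.

\end{thebibliography}

\end{document}
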